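\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jk}{\langle k\rangle}
\numberwithin{equation}{section}

\title[Soliton Resolution for KP I on a Cylinder]{Soliton Resolution for the Kadomtsev-Petviashvili I Equation on a Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

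\begin{document}

\begin{abstract}
We prove soliton resolution for the KP I equation on $\R_x\times\T_y$. The initial data are smooth and exponentially localized, of any size, and subject to no spectral assumption. As an application, we show that subcritical line solitons, outside one sequence of speeds, are asymptotically stable under localized perturbations even in $y$, while a generic perturbation converges to a nearby chain of lumps. The main step is to show that a nonlocal Riemann-Hilbert problem becomes scalar in every large-time limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that localized solutions of the Kadomtsev-Petviashvili I (KP I) equation on a cylinder break up into solitons and a remainder that tends to zero. The equation is
\begin{equation}\label{KP}
u_t+6uu_x+u_{xxx}=3w_y,\qquad w=\partial_x^{-1}u_y,\qquad u|_{t=0}=u_0,
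\end{equation}
for a real function $u(t,x,y)$ with $(x,y)\in\Sigma=\R\times\T$, $\T=\R/2\pi\Z$. Other periods reduce to this one by scaling. Equation \eqref{KP} is the compatibility condition for
\begin{equation}\label{Lax}
\begin{aligned}
L\psi&:=(i\partial_y+\partial_x^2+u)\psi=0,\\
M\psi&:=(\partial_t+4\partial_x^3+6u\partial_x+3u_x-3iw)\psi=0.
\end{aligned}
\end{equation}
For $u=0$ this system has the solutions
\[
e_k=e^{i\theta(k)},\qquad \theta(k)=kx-k^2y+4k^3t.
\]
We write $k\sim l$ if $k^2-l^2\in\Z$, that is, if $e_l/e_k$ is periodic in $y$.

There are two basic families of traveling waves on $\Sigma$. The first consists of the \emph{line solitons} $Q_\kappa=2\kappa^2\sech^2\kappa(x-4\kappa^2t)$. The second consists of the \emph{lump chains} (see Zaitsev \cite{Za}, and \cite{LGZZ} for the history). For distinct $k\sim l$ in the upper half-plane these are
\begin{equation}\label{chain}
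\begin{gathered}
Q_{k,l}=2\partial_x^2\log\big(\cosh\im\vartheta+\rho\cos\re\vartheta\big),\\
\vartheta=\theta(k)-\theta(l),\qquad \rho=\frac{2\sqrt{\im k\,\im l}}{|k-\bar l|}<1 .
\end{gathered}
\end{equation}
The velocity of $Q_{k,l}$ in the $x$ direction is
\begin{equation}\label{vel}
\begin{aligned}
c(k,l)&=-4\,\frac{\im(k^3-l^3)}{\im(k-l)}\\
&=12\re k\re l+4\big((\im k)^2+\im k\im l+(\im l)^2\big).
\end{aligned}
\end{equation}
We use \eqref{vel} for any distinct non-real $k\sim l$; such points have distinct imaginary parts. In particular, $c(i\kappa,-i\kappa)=4\kappa^2$.

The soliton resolution conjecture predicts that waves of this kind are all that survives of a solution at large times. In one space dimension, integrability has led to proofs for, among others, the KdV equation (Eckhaus and Schuur \cite{ES}), the focusing cubic Schr\"odinger equation (Borghese, Jenkins, and McLaughlin \cite{BJM}), and the Benjamin-Ono equation (Gassot, G\'erard, and Miller \cite{GGM}). Many such results use the steepest descent method of Deift and Zhou \cite{DZ} for matrix Riemann-Hilbert problems.

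For KP I on the plane, the inverse problem is a \emph{nonlocal} Riemann-Hilbert problem, found by Manakov \cite{Ma} and analyzed by Zhou \cite{Zh}. Donmazov, Liu, and Perry \cite{DLP} combined the oscillation of its jump with $L^2$ estimates to obtain pointwise decay for small data without lumps. Small solutions on the plane have also been studied by PDE methods, by Hayashi and Naumkin \cite{HN} and by Harrop-Griffiths, Ifrim, and Tataru \cite{HIT}. Mendez, Mu\~noz, Poblete, and Pozo \cite{MMPP} proved decay of large solutions in certain regions. For scattering in the KP II equation, see Chen \cite{Ch}.

On the cylinder, Ionescu and Kenig \cite{IK} proved global well-posedness, and Robert \cite{Ro} extended it to the energy space
\[
\mathbf E=\{u:\ u,\ u_x,\ \partial_x^{-1}u_y\in L^2(\Sigma)\}.
\]
Rousset and Tzvetkov (see \cite{RT}) proved that $Q_\kappa$ is orbitally stable for $\kappa<1$ and unstable for $\kappa>1$. Yamazaki \cite{Ya} proved orbital stability for $\kappa=1$ and for the Zaitsev waves that bifurcate there. For KP II, Mizumachi and Tzvetkov \cite{MT} proved that the line soliton is also asymptotically stable, and \cite{RT} points out that its theorem for KP I has no such conclusion. To our knowledge, neither asymptotic stability nor soliton resolution has been established for \eqref{KP}.

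The linear equation shows one difficulty. Its plane waves are $e_l/e_k$ with $k\sim l$ real, and their group velocity is $12kl$. In every nonzero transverse mode this velocity takes all real values. Solitons therefore never outrun the radiation, and the monotonicity of mass used for KdV and KP II is unavailable.

To state our results, let $\gamma>0$. Let $\mathcal D_\gamma$ be the set of real $u_0$ such that $e^{\gamma|x|}\partial^\alpha u_0\in L^2(\Sigma)$ for all $\alpha$ and
\begin{equation}\label{constraints}
\partial_y\int u_0\,dx=\partial_y\int xu_0\,dx=0 .
\end{equation}
These are the usual constraints, which place $u_0$ in the space used in \cite{IK,RT}. For non-real $k$, let $e_k\mu(k)$ be the solution of $L\psi=0$ for which $\mu$ is bounded, periodic in $y$, and tends to $1$ as $x\to+\infty$. We will show that at $t=0$ the function $\mu$ is meromorphic in $\C\setminus\R$ with finitely many poles. Let $q$ be the monic polynomial whose roots are these poles, counted with their orders, and set
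\[
\Xi(k)=q(k)\overline{q(\bar k)},\qquad \Lambda=\{k:\Xi(k)=0\},\qquad r=\deg q .
\]

Given $c\in\R$, divide $\Lambda$ into \emph{blocks}: two points $k,l$ lie in the same block if $k\sim l$ and $\im(ck+4k^3)=\im(cl+4l^3)$. For $k\ne l$ the second condition says that $c(k,l)=c$. A \emph{soliton cluster of velocity $c$} is a nonzero, real, smooth solution of \eqref{KP}, exponentially decaying in $x$, of the form
\begin{equation}\label{cluster}
v=2\partial_x^2\log\Wr(f_1,\dots,f_r).
\end{equation}
Here $\Wr$ is the Wronskian in $x$, and the span of the $f_j$ is invariant under $y\mapsto y+2\pi$. Each $f_j$ is a linear combination of functions $\partial_k^me_k$, with $k$ in a single block and $m$ less than the multiplicity of $k$ in $\Xi$. Thus a cluster is an exact multi-soliton whose constituents all have velocity $c$. Only the finitely many velocities $c(k,l)$ with $k,l\in\Lambda$ can occur.

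\begin{theorem}\label{thm:main}
Let $u_0\in\mathcal D_\gamma$ and $2<p<6$. There is an integer $J_0$ with the following property. Every sequence $t_n\to\infty$ has a subsequence along which
\begin{equation}\label{resolution}
\Big\|u(t_n,x,y)-\sum_{j=1}^Jv_j(0,x-x_{j,n},y)\Big\|_{L^p(\Sigma)}\longrightarrow0 .
\end{equation}
Here $J\le J_0$, each $v_j$ is a soliton cluster of some velocity $c_j$, $x_{j,n}/t_n\to c_j$, and $|x_{i,n}-x_{j,n}|\to\infty$ for $i\ne j$. Moreover, $\|u(t)\|_{L^p}\to0$ if and only if $\Lambda$ is empty.
\end{theorem}

When there are no coincidences in $\Lambda$, the resolution takes its classical form.

\begin{theorem}\label{thm:simple}
Suppose in addition that the roots of $\Xi$ are simple, and that different pairs $\{k,l\}\subset\Lambda$ with $k\sim l$, $k\neq l$, have different velocities unless they are complex conjugates. Then there are line solitons or lump chains $Q^1,\dots,Q^J$, with velocities $c_j$, and functions $x_j(t),y_j(t)$ such that
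\[
\lim_{t\to\infty}\Big\|u(t,x,y)-\sum_{j=1}^JQ^j\big(0,x-x_j(t),y-y_j(t)\big)\Big\|_{L^p(\Sigma)}=0,
\]
with $x_j(t)/t\to c_j$ and $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$.
\end{theorem}

Finally, we determine the fate of a perturbed stable line soliton. We assume
\begin{equation}\label{nonexc}
9(1-\kappa^2)(m-\kappa^2)\ne\kappa^4,\qquad m=2,3,\dots .
\end{equation}
This excludes a sequence of values of $\kappa$ that begins at $0.956\ldots$ and increases to $1$.

\begin{theorem}\label{thm:line}
Let $0<\gamma<\kappa<1$ and $2<p<6$, and assume \eqref{nonexc}. There are $\eps_0,\sigma>0$ with the following property. If $u_0\in\mathcal D_\gamma$ and
\begin{equation}\label{ball}
\eps:=\big\|e^{\gamma|x|}(u_0-Q_\kappa(0))\big\|_{H^1(\Sigma)}<\eps_0,
\end{equation}
then there are a point $k_+=i\kappa+O(\eps)$, a traveling wave $Q$, and functions $x(t),y(t)$ such that
\[
\lim_{t\to\infty}\big\|u(t,x,y)-Q(0,x-x(t),y-y(t))\big\|_{L^p(|x-4\kappa^2t|<\sigma t)}=0 .
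\]
\begin{enumerate}[(i)]
\item If $\re k_+=0$, then $Q$ is the line soliton $Q_{\im k_+}$. This is the case whenever $u_0$ is even in $y$.
\item If $\re k_+\ne0$, then $Q$ is a lump chain $Q_{k_+,l}$ with $l^2-k_+^2$ a positive integer. This is the case on an open dense subset of the ball \eqref{ball}.
\end{enumerate}
\end{theorem}

All three theorems follow from Theorem \ref{thm:limit}, as we show in \S\ref{sec:asy}.

\begin{remark}
Embedded eigenvalues, threshold resonances, and multiple poles are all allowed in Theorem \ref{thm:main}. We obtain neither a rate of decay nor an asymptotic profile for the remainder.
\end{remark}

The paper is organized as follows. In \S\ref{sec:mu} we construct $\mu$ and follow it in time. In \S\ref{sec:jump} we factor its jump across $\R$, using a triangular structure like that of \cite{Ma,Zh}. In \S\ref{sec:est} we prove Hardy space bounds that are uniform in time; they rest on the unitarity of the flow of $M$ and need no smallness. In \S\ref{sec:limit} we show that the nonlocal part of the jump disappears in the limit along any ray. The scalar jump that remains is removed by an analogue of the function $\delta$ of \cite{DZ}. The conclusion, that limit points are reflectionless, is in the spirit of Remling's theorem on Jacobi matrices \cite{Re}. Appendix \ref{app} contains the facts about the Cauchy problem that we need.

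\subsection{Notation}
We write $D=-i\partial_x$, $\jk=(1+|k|^2)^{1/2}$, $f^*(k)=\overline{f(\bar k)}$, $\N=\{1,2,\dots\}$, and $\N_0=\N\cup\{0\}$. Constants $C$ and exponents $N$ may change from line to line. We use the spaces
\begin{gather*}
X^s=C_b(\R;H^s(\T)),\qquad X=X^1,\qquad Y=e^{\gamma|x|/4}X,\\
L^1H^s=L^1(\R;H^s(\T)),\qquad
\mathbf H=\{f:\ f,\ f_x,\ |\partial_y|^{1/2}f\in L^2(\Sigma)\}.
\end{gather*}
We have $\mathbf E\subset\mathbf H\subset L^6$, and the embedding of $\mathbf H$ in $L^p_{\rm loc}$ is compact for $p<6$. The norm of $L^2_{\rm ul}$ is the supremum of the $L^2$ norms over unit $x$-intervals. Except in the Sobolev spaces above, $H^2(\C^\pm)$ denotes a Hardy space. The Smirnov class consists of the quotients of bounded holomorphic functions by outer functions, and a Smirnov function with $L^2$ boundary values belongs to $H^2(\C^\pm)$.

\section{Scattering Solutions}\label{sec:mu}

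\subsection{The Green's Function}
Let $\Delta_k=i\partial_y+\partial_x^2+2ik\partial_x$. For $k\notin\R$, let $G_k$ act on the coefficient of $e^{iny}$ by convolution with
\begin{equation}\label{green}
g_n(x)=\sum_{l^2=k^2-n}\frac{e^{i(l-k)x}}{2il}\,\sigma_l(x),\qquad
\sigma_l=\begin{cases}\ \ 1_{x>0},&\im l>\im k,\\-1_{x<0},&\im l\le\im k,\end{cases}
\end{equation}
interpreted as a limit if $l=0$. Then
\begin{equation}\label{gbd}
|g_n|\le\min\big\{|k^2-n|^{-1/2},\,2|\im k|^{-1}\big\},\qquad |g_n'|\le1+|k||g_n| .
\end{equation}
Indeed, each exponential in \eqref{green} is bounded by $1$ on the support of $\sigma_l$. If $|l|\le|\im k|/2$, then $\sigma_l=\sigma_{-l}$ and $|g_n|\le|x|e^{-|x\im k|/2}$.

For fixed $k$, choose $\eps>0$ so that $|\im(l-k)|\ge3\eps$ whenever $l\sim k$, $l\ne k$. Then
\begin{equation}\label{gdecay}
|g_n(x)|\le C_k\min\{1,e^{-2\eps x}\}.
\end{equation}
For $f\in L^1H^1$, the function $G_kf$ is the only solution in $X$ of $\Delta_k\nu=f$ that tends to zero as $x\to+\infty$. The equation for $\mu$ is therefore
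\begin{equation}\label{inteq}
\mu+G_k(u\mu)=1 .
\end{equation}

\begin{lemma}\label{lem:elliptic}
Let $k\notin\R$ and $v\in L^1H^1\cap L^\infty$. Suppose that $\nu\in X$ and that $\nu+G_k(v\nu)$ is a constant.
\begin{enumerate}[(i)]
\item We have $\|\nu_x\|_{L^2}+\||\partial_y|^{1/2}\nu\|_{L^2}\le C_k\|v\nu\|_{L^2}$.
\item If the constant is zero and $\nu\ne0$, then $\|v\|_{L^3}\ge c_k>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The symbol of $-\Delta_k$ is $(\xi+k-l)(\xi+k+l)$, where $l^2=k^2-n$. Its modulus is at least $c_k(|\xi|+|n|^{1/2})$, which gives (i).

For (ii), note that by \eqref{gdecay} the operator $G_k1_{x>x_0}v$ is, for large $x_0$, a contraction on both $X$ and $e^{-2\eps x}X$ over the half-line $x>x_0$. Hence $\nu=O(e^{-2\eps x})$, and $e^{\eps x}\nu\in L^2$. With $\xi+i\eps$ in place of $\xi$, the symbol has modulus at least $c_k(1+|\xi|+|n|^{1/2})$. Thus
\[
\|e^{\eps x}\nu\|_{L^6}\le C\|e^{\eps x}\nu\|_{\mathbf H}\le C_k\|v\|_{L^3}\|e^{\eps x}\nu\|_{L^6}.\qedhere
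\]
\end{proof}

\subsection{Time Zero}
We first record the conservation of flux. Let $\lambda\in\R\setminus\Z$, and let $l$ run over the real numbers with $l^2-\lambda\in\Z$. The solutions of $L\psi=0$ with multiplier $e^{-2\pi i\lambda}$ in $y$ that we use at $t=0$ all consist of a free wave plus a Green's function applied to $u_0\psi$. Since $u_0$ decays exponentially,
\begin{equation}\label{asym}
\psi=\sum_lc_l^\pm e_l+O(e^{-\eps|x|})\quad\text{as }x\to\pm\infty,\qquad\sum_l l^4|c_l^\pm|^2<\infty .
\end{equation}
The expansion holds in $L^2(\T)$ and may be differentiated once in $x$. Define the \emph{incoming} and \emph{outgoing amplitudes} by
\[
(a_l,b_l)=(c_l^-,c_l^+)\ \text{ for }l>0,\qquad (a_l,b_l)=(c_l^+,c_l^-)\ \text{ for }l<0.
\]
For two such solutions, $\int_\T(\psi_x\overline{\psi'}-\psi\overline{\psi'_x})\,dy$ is independent of $x$. Comparing its values at $\pm\infty$ gives
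\begin{equation}\label{flux}
\langle\psi,\psi'\rangle:=\sum_l|l|\,a_l\overline{a_l'}=\sum_l|l|\,b_l\overline{b_l'} .
\end{equation}
We write $\|\psi\|^2=\langle\psi,\psi\rangle$.

\begin{proposition}\label{prop:zero}
At $t=0$, the solution of \eqref{inteq} is meromorphic in $\C\setminus\R$ and has finitely many poles. There is a discrete set $Z\subset\R$, with $0\in Z=Z+1$, such that
\begin{equation}\label{hbd}
\|q(k)\mu(k)\|_X\le Ch(k)^N,\qquad h(k):=\jk\max\{1,\dist(k^2,Z)^{-1}\}.
\end{equation}
As a $Y$-valued function, $\mu$ extends continuously from each half-plane to the real points with $k^2\notin Z$.
\end{proposition}

\begin{proof}
By \eqref{gbd}, $G_ku_0$ is a norm limit of operators with finitely many modes and a compactly supported potential. It is thus a holomorphic family of compact operators on $X$. There is $K$ such that its norm is at most $1/2$ when $|\im k|\ge K$ or $|\im k^2|\ge K$. Hence $\mu$ is meromorphic, and it is bounded in that region. We divide the rest of the plane into two parts.

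\medskip
(i) Bounded $k$. Near $k_*\in\R$, keep the $\sigma_l$ fixed at their values on one side of the axis. Continue the roots $l$ analytically in $\zeta=k-k_*$, or in $\zeta=(k^2-k_*^2)^{1/2}$ if $k_*^2\in\N$. For small $|\zeta|$ the kernels grow more slowly than $e^{\gamma|x|/8}$. So $G_ku_0$ continues to a family of compact operators on $Y$, holomorphic except for at most a simple pole of rank one at $\zeta=0$. For non-real $k$, its kernels on $X$ and on $Y$ agree after adding the identity. By the meromorphic Fredholm theorem \cite[Theorem XIII.13]{RS}, $\mu$ is meromorphic in $\zeta$ with values in $Y$. Its poles therefore do not accumulate at $k_*$. Inserting the resulting bound in \eqref{inteq} gives $\|\mu\|_X\le C|k-k_*|^{-N}$ near $k_*$, with $N=0$ except at a discrete set of $k_*$.

\medskip
(ii) Large $k$. Suppose first that $k$ lies in the first quadrant. Write $k^2=m+\lambda$, where $m\in\N$ is large and $\lambda$ lies in the rectangle $|\re\lambda|\le\frac12$, $0\le\im\lambda\le K$. Let $l_n$ be the square root of $\lambda-n$ in the first quadrant, so that $k=l_{-m}$. The resolvent $\Gamma=(i\partial_y+\partial_x^2+\lambda)^{-1}$ has kernel $e^{il_n|x|}/(2il_n)$ in mode $n$. For $\phi=e^{ikx-imy}\mu$, equation \eqref{inteq} becomes
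\begin{equation}\label{phieq}
(1+\Gamma u_0-\cE\cF)\phi=e^{ikx-imy},
\end{equation}
where
\[
\cE a=\sum_{n\le-m}a_ne^{il_nx+iny},\qquad
(\cF\phi)_n=\frac1{2il_n}\int e^{-il_nx}(u_0\phi)_n\,dx\quad(n\le-m).
\]
Let $\mathcal H_m\subset H^1(\T)$ be spanned by the modes $n\le-m$. On these modes $|\im l_n|\le Cm^{-1/2}$. Hence $\cE:\mathcal H_m\to Y$ is uniformly bounded, and $\cF:Y\to\mathcal H_m$ has norm $O(m^{-1/2})$. Both are holomorphic in $\lambda$ near the rectangle.

The operator $R=(1+\Gamma u_0)^{-1}$ exists on $Y$ for $\im\lambda>0$, because the self-adjoint operator $L$ has no non-real eigenvalue. As in (i), it continues meromorphically across the real axis, in the variable $\sqrt\lambda$ near $0$. It thus has finitely many poles in the rectangle, all real. Put
\[
S_m=1-\cF R\cE .
\]
For real $\lambda$ other than $0$ and these poles, the solution $e^{-i\lambda y}R\cE a$ has incoming amplitudes $a$. Its outgoing amplitudes with $l\ge l_{-m}$ are $S_ma$. By \eqref{flux}, each matrix entry of $S_m$ stays bounded as a pole of $R$ is approached along the real axis. So $S_m$ has no pole there. The maximum principle on fixed small discs about these poles gives
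\begin{equation}\label{Sm}
\|S_m-1\|\le Cm^{-1/2}\quad\text{on the whole rectangle.}
\end{equation}
For large $m$, the operator in \eqref{phieq} therefore has the inverse $R+R\cE S_m^{-1}\cF R$. It follows that $\mu$ has no pole. Using \eqref{inteq} to pass from $Y$ to $X$, we obtain \eqref{hbd} as soon as $Z$ contains the real poles of $R$.

Complex conjugation together with $y\mapsto-y$ sends $k$ to $-\bar k$ and preserves the form of \eqref{inteq}. The reflection $x\mapsto-x$ sends $k$ to $-k$ and changes only the choice of $\sigma_k$; this replaces $n\le-m$ by $n<-m$ above. The other quadrants follow. Finally, we add to $Z$ the squares of the finitely many remaining singular points from (i), and their integer translates.
\end{proof}

\subsection{Time Evolution}
The flow does not preserve exponential decay. We show instead that it creates no new singularity in $k$.

\begin{proposition}\label{prop:time}
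For every $t$, equation \eqref{inteq} with potential $u(t)$ has a solution $\mu(k;t)$ such that $\nu=q\mu$ is holomorphic in $\C\setminus\R$ and $e_k\mu$ solves \eqref{Lax}. Given $T$, this solution is bounded for $|t|\le T$ and $|\im k|$ large. For $|s|,|t|\le T$ and each $\alpha$,
\begin{equation}\label{gronwall}
\|\partial_{x,y}^\alpha\nu(k;t)\|_X\le\exp(C\jk^N)\,\|\nu(k;s)\|_X ,
\end{equation}
where $C$ and $N$ do not depend on $k$.
\end{proposition}

\begin{proof}
We use Lemma \ref{lem:pde} throughout. Let $X_m$ be the space of $f$ with $\partial_x^jf\in X^{1+(m-j)/2}$ for $0\le j\le m$. By \eqref{gbd}, $G_ku$ maps $X_m$ to $X_{m+1}$, holomorphically in $k$ and continuously in $t$.

\medskip
(i) Large $|\im k|$. Here \eqref{inteq} is solved by a Neumann series. For arbitrary smooth $u$ and $w$,
\[
[M,L]=(u_t+6uu_x+u_{xxx}-3w_y)+6i(w_x-u_y)\partial_x+3i(w_x-u_y)_x .
\]
Multiply $u$ and $w$ by $\eta(\eps x)$, where $\eta\in C_c^\infty$ equals $1$ near $0$. Denote the corresponding objects by $u_\eps,L_\eps,M_\eps,\mu_\eps$. The coefficients of $[M_\eps,L_\eps]$ consist of $6(\eta^2-\eta)uu_x$ and of terms containing a derivative of the cutoff. They tend to zero in $L^1H^1$, the latter by the Cauchy-Schwarz inequality. The function $f_\eps=e_k^{-1}M_\eps(e_k\mu_\eps)$ lies in $X$, vanishes at $x=+\infty$, and solves
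\[
(\Delta_k+u_\eps)f_\eps=-e_k^{-1}[M_\eps,L_\eps](e_k\mu_\eps).
\]
Hence $f_\eps\to0$ in $X$. Since $\mu_\eps\to\mu$ in every $X_m$, we get $M(e_k\mu)=0$, that is,
\begin{equation}\label{teq}
\mu_t=\mathcal B\mu:=-\big(4\partial_x^3+12ik\partial_x^2-12k^2\partial_x+6u(\partial_x+ik)+3u_x-3iw\big)\mu .
\end{equation}

\medskip
(ii) Continuation. Iterating \eqref{inteq} turns \eqref{teq} into
\[
\mu_t=\mathcal B(-G_ku)^3\mu+\mathcal B\sum_{j=0}^2(-G_ku)^j1 .
\]
This is a linear ODE in $X$ whose coefficients are bounded operators, holomorphic in $k\in\C\setminus\R$. Its solution with initial value $\mu(k;0)$ continues $\mu(k;t)$ in such a way that $q\mu$ is holomorphic. Equations \eqref{inteq} and \eqref{teq} persist by analyticity.

\medskip
(iii) The estimate. For $|n|\ge2\jk^2$ we have $|g_n|\le C|n|^{-1/2}$. We use \eqref{inteq} on these modes and the trivial bound on the others, and find
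\[
\|\nu\|_{X^{s+1/2}}\le C\big(\jk+\|u\|_{L^1H^s}\big)\|\nu\|_{X^s},\qquad s\ge1 .
\]
Derivatives in $x$ are then estimated from the ODE $\nu_{xx}+2ik\nu_x=-i\nu_y-u\nu$ on intervals of length $\jk^{-1}$. Thus $\|\partial_{x,y}^\alpha\nu\|_X\le C\jk^N\|\nu\|_X$, uniformly up to the real axis. Gronwall's inequality applied to \eqref{teq} gives \eqref{gronwall}.
\end{proof}

By Fatou's theorem and equicontinuity, the limits
\[
\psi^\pm(k)=e_k\,\mu(k\pm i0)
\]
exist for almost every real $k$, locally uniformly in $(t,x,y)$. They solve \eqref{Lax} and inherit the bounds \eqref{hbd} and \eqref{gronwall}. We also note the identity
\begin{equation}\label{wronsk}
\frac1{2\pi}\int_\T\big(2ik\mu\mu^*+\mu_x\mu^*-\mu\mu_x^*\big)\,dy=2ik,\qquad k\notin\R .
\end{equation}
Its left side is independent of $x$ and can be evaluated at $x=+\infty$.

\section{The Nonlocal Jump Relation}\label{sec:jump}

The boundary value $\psi^-(k)$ is a superposition of all the $\psi^+(l)$ with $l\sim k$. In this section we put that relation in a form adapted to large times. We work at $t=0$ and fix a real $\lambda\notin Z$. All indices $k,l$ are real, with squares congruent to $\lambda$ modulo $1$. Orthogonality and closure refer to the inner product \eqref{flux} on incoming amplitudes.

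\begin{lemma}\label{lem:biorth}
We have $\langle\psi^+(k),\psi^-(l)\rangle=|k|\delta_{kl}$ and $\|\psi^\pm(k)\|\le Ch(k)^N$. The $\psi^+(l)$ span a dense subspace.
\end{lemma}

\begin{proof}
When $k$ moves off the real axis, $\im l=(k/l)\im k$ to first order. By \eqref{green} and \eqref{inteq}, $c_l^-=0$ if $\im l>\im k$, and $c_l^+=\delta_{kl}$ otherwise. Checking the two signs of $l$, we find
\begin{align*}
\psi^+(k):&\quad a_l=0\ \text{ for }l<k,\qquad b_l=0\ \text{ for }l>k,\\
\psi^-(k):&\quad a_l=0\ \text{ for }l>k,\qquad b_l=0\ \text{ for }l<k.
\end{align*}
In both cases $c_k^+=1$. If $k\ne l$, one of the two sums in \eqref{flux} for $\langle\psi^+(k),\psi^-(l)\rangle$ has no nonzero term. If $k=l$, each sum has one term, and in one of them this term is $|k|$. The norm bound follows from \eqref{inteq} and \eqref{hbd}.

For density, take $|\lambda|\le\frac12$ and let $a$ be finitely supported. Applying $R$ to the free wave with amplitudes $a$ gives a solution $\psi_a$ with incoming amplitudes $a$. Let $m$ be large, let $\ell=l_{-m}$, and let $b^{(m)}\in\mathcal H_m$ consist of the outgoing amplitudes of $\psi_a$ with $l\ge\ell$. Then
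\[
\psi'=\psi_a-e^{-i\lambda y}R\cE S_m^{-1}b^{(m)}
\]
has no outgoing amplitude with $l\ge\ell$ and no incoming amplitude with $l\le-\ell$. By \eqref{Sm}, $\psi'\to\psi_a$ as $m\to\infty$.

The amplitude $a_l$ of $\psi^+(l)$ is nonzero, by biorthogonality. We can therefore subtract multiples of $\psi^+(l)$, $|l|<\ell$, in increasing order of $l$, until only incoming amplitudes $a'\in\mathcal H_m$ remain. This creates no outgoing amplitude with $l\ge\ell$. By \eqref{flux}, incoming amplitudes determine outgoing ones, so $S_ma'=0$. Hence $a'=0$, and $\psi'$ lies in the span of the $\psi^+(l)$.
\end{proof}

\begin{proposition}\label{prop:jump}
Let $B$ be a finite set of indices with $k\notin B$. Let $\chi$ be the component of $\psi^-(k)$ orthogonal to the $\psi^-(l)$, $l\in B$, and let $\omega=\|\chi\|^2/|k|$. Then
\begin{align}
\chi-\psi^-(k)&\in\operatorname{span}\{\psi^-(l):l\in B\},\label{jump-}\\
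\chi-\omega\psi^+(k)&\in\overline{\operatorname{span}}\{\psi^+(l):l\notin B,\ l\ne k\},\label{jump+}
\end{align}
and $|\log\omega|\le C(1+\log h(k))$.
\end{proposition}

\begin{proof}
Relation \eqref{jump-} holds by definition. Since $\langle\chi,\psi^-(k)\rangle=\omega|k|$, the vector $\chi-\omega\psi^+(k)$ is orthogonal to $\psi^-(l)$ for $l\in B\cup\{k\}$. Approximate it by finite combinations of the $\psi^+(l)$. By biorthogonality, the coefficients with $l\in B\cup\{k\}$ tend to zero, which proves \eqref{jump+}. Finally, $\langle\psi^+(k),\chi\rangle=|k|$, so
\[
|k|\,\|\psi^+(k)\|^{-2}\le\omega\le|k|^{-1}\|\psi^-(k)\|^2 .\qedhere
\]
\end{proof}

\section{Estimates Uniform in Time}\label{sec:est}

A \emph{cell} is an interval of real $k$ on which $k^2$ runs between two consecutive integers. The norm $\|\psi\|$ is always computed at $t=0$.

\begin{lemma}\label{lem:bessel}
For $k$ in a cell $I$, let $\psi_k$ be a finite linear combination of the $\psi^\pm(l)$, $l\sim k$, with measurable coefficients. Suppose that $\|\psi_k\|^2\le|k|$. Then for all $(t,y)$ and all compactly supported $f\in L^2(\R)$,
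\[
\int_I\Big|\int\psi_k(t,x,y)f(x)\,dx\Big|^2dk\le4\pi\|f\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
By monotone convergence, we may restrict to a set of $k$ on which $h(k)$, the coefficients, and the indices $l$ are bounded. For bounded $\beta$ supported on this set, put $\Psi=\int\beta(k)\psi_k\,dk$. By duality it suffices to prove that
\begin{equation}\label{packet}
\|\Psi(t,\cdot,y)\|_{L^2(\R)}^2\le4\pi\|\beta\|_{L^2}^2 .
\end{equation}

The function $\Psi$ solves \eqref{Lax}, and its $x$-derivatives are bounded, locally uniformly in $t$. We have
\[
\partial_y|\Psi|^2=-2\partial_x\im(\bar\Psi\Psi_x),\qquad
\partial_t|\Psi|^2=\partial_x\big(12|\Psi_x|^2-4\partial_x^2|\Psi|^2-6u|\Psi|^2\big).
\]
Let $m_\eps=\int\sech(\eps x)|\Psi|^2dx$. We integrate by parts until every term contains an undifferentiated factor of $\Psi$, and obtain
\[
|\partial_ym_\eps|+|\partial_tm_\eps|\le C\eps\int\sech(\eps x)|\Psi|\,dx\le C\eps^{1/2}m_\eps^{1/2}.
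\]
Letting $\eps\to0$ shows that the left side of \eqref{packet} is independent of $(t,y)$.

Now take $t=0$ and $y=2\pi j$, and use \eqref{asym} on each half-line. The remainders contribute an integral $\int e^{-2\pi ijk^2}\beta(k)\mathcal R_k\,dk$ with $\mathcal R_k$ bounded in $L^2(\R)$. This tends to zero as $j\to\infty$, by the Riemann-Lebesgue lemma. As $k$ runs over $I$, the different branches $l$ run over disjoint intervals, and $l\,dl=k\,dk$. By Plancherel's theorem and \eqref{flux}, the main terms have squared norm at most
\[
2\pi\int|\beta|^2\sum_l\frac{|l|}{|k|}\big(|c_l^+|^2+|c_l^-|^2\big)dk=4\pi\int|\beta|^2\frac{\|\psi_k\|^2}{|k|}\,dk .\qedhere
\]
\end{proof}

Since $\jk^{-2}\log h$ is integrable on $\R$, there is in each half-plane an outer function $O$ with $|O|=h^{-N_1}$ on $\R$. We fix $N_1$ large.

\begin{proposition}\label{prop:hardy}
Let $f\in L^2(x_0,x_0+\ell)$, and let
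\[
F(k)=\int\mu(k;t,x,y)e^{ik(x-x_0)}f(x)\,dx.
\]
Then
\[
\|OqF\|_{H^2(\C^+)}+\|e^{-ik\ell}OqF\|_{H^2(\C^-)}\le C\|f\|_{L^2},
\]
where $C$ depends only on $u_0$. Consequently,
\begin{equation}\label{ul}
\sup_{t,y}\|q(k)\mu(k;t,\cdot,y)\|_{L^2_{\rm ul}}\le C|\im k|^{-1/2}
\end{equation}
for non-real $k$ in any compact set that contains no real point with $k^2\in Z$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:bessel} to $|k|^{1/2}\psi^\pm(k)/\|\psi^\pm(k)\|$ and sum over the cells. For $N_1$ large, this bounds the boundary values of $OqF$ in $L^2(\R)$. It remains to check membership in the Smirnov class, which we do in $\C^+$.

Let $O_1$ be the outer function with boundary modulus $\max\{1,|qF|\}$, and consider $qF/((k+i)^rO_1)$. Its boundary values are bounded by $1$, and it is bounded for $\im k$ large. By \eqref{hbd} and \eqref{gronwall}, it is everywhere at most $\exp(C\jk^N)h(k)^N$. We apply the Phragm\'en-Lindel\"of principle, first near each real point with $k^2\in Z$ and then in a horizontal strip. This shows that the function is bounded, so $qF$ is in the Smirnov class.

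Estimate \eqref{ul} follows from the pointwise bound for Hardy functions, with $\ell=1$.
\end{proof}

\section{The Large-Time Limit}\label{sec:limit}

In this section we prove:

\begin{theorem}\label{thm:limit}
Suppose that $t_n\to\infty$, that $x_n/t_n\to c\in\R$, and that $u(t_n,\cdot+x_n,\cdot)$ has a nonzero weak limit. Then this limit is $v(0)$ for a soliton cluster $v$ of velocity $c$. Moreover, $\|v(0)\|_{L^3}\ge c_0>0$, where $c_0$ depends only on $\Lambda$.
\end{theorem}

Let $u_n,w_n,\mu_n$ be the functions $u,w,\mu$ evaluated at $(t+t_n,x+x_n,y)$. The solution is bounded in $\mathbf E$. Hence, along a subsequence, $u_n\to v$ in $C_{\rm loc}(\R;L^2_{\rm loc})$ and $w_n\rightharpoonup\tilde w$, where $v,v_x,\tilde w\in L^\infty_tL^2(\Sigma)$. By \eqref{ul} and Montel's theorem, we may also assume that $q\mu_n\to q\mu_\infty$ weakly in $L^2_{\rm loc}$, locally uniformly in $k\notin\R$.

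We show in \S\ref{sub:scalar} that $\mu_\infty$ is rational in $k$ up to a scalar factor. In \S\ref{sub:recon} we reconstruct $v$ from it, and in \S\ref{sub:vel} we show that only the velocity $c$ is present.

\subsection{Reduction to a Scalar Jump}\label{sub:scalar}

\begin{proposition}\label{prop:poly}
There is a holomorphic function $\delta$ on $\C\setminus\R$, depending only on $u_0$ and $c$, such that $\delta\delta^*=1$ and $P=q\delta\mu_\infty$ is a polynomial in $k$. The coefficients of $P$ are bounded in $L^\infty_{t,y}L^2_{\rm ul}$ by a constant depending only on $u_0$.
\end{proposition}

\begin{proof}
Let $\theta_n(k)=kx_n+4k^3t_n$. Fix $f\in C_c(\R^3)$, and write $\|f\|$ for its norm in $L^1_{t,y}L^2_x$. For a function $\psi$ of $(t,x,y)$, put
\[
[\psi]_n=e^{-i\theta_n(k)}\int\psi(t+t_n,x+x_n,y)\,e^{ik^2y-4ik^3t}f\,dt\,dx\,dy .
\]
For families as in Lemma \ref{lem:bessel}, Minkowski's inequality gives
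\begin{equation}\label{bracket}
\big\|[\psi_k]_n\big\|_{L^2(I)}\le C\|f\| .
\end{equation}
The functions $[\psi^\pm(k)]_n$ are the boundary values $F_n^\pm$ of $F_n=\int\mu_ne^{ikx}f$. Let $F=\int\mu_\infty e^{ikx}f$. By Proposition \ref{prop:hardy}, $OqF_n\to OqF$ weakly in both Hardy spaces, up to fixed exponential factors. So $F_n^\pm\rightharpoonup F^\pm$ in $L^2$ on compact sets where $k^2\notin Z$.

Let $U$ be the set of real $k$ such that $k^2\notin Z$ and $12kl\ne c$ for all real $l\sim k$, $l\ne k$. It is open and has countable complement. Fix a compact interval $I_0\subset U$.

\medskip
(i) The oscillatory terms. Let $l=l(k)\ne k$ be a real branch of the relation $l\sim k$ on $I_0$, and use $l$ as the variable. Then
\begin{equation}\label{phase}
\frac1{t_n}\frac d{dl}\big(\theta_n(l)-\theta_n(k)\big)\longrightarrow(l-k)\Big(12l-\frac ck\Big).
\end{equation}
The limit does not vanish; let $\pm$ be its sign. We claim that
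\begin{equation}\label{kill}
[\psi^\pm(l)]_n\rightharpoonup0\quad\text{in }L^2(I_0).
\end{equation}
By \eqref{bracket}, it suffices to test against a smooth compactly supported $\beta(l)$. We have
\[
[\psi^\pm(l)]_n=e^{i(\theta_n(l)-\theta_n(k))}\Phi_n(l),
\]
where $\Phi_n$ is holomorphic and bounded in a one-sided neighborhood $0<\pm\im l<\eps$. There $|\Phi_n|\le C|\im l|^{-1/2}$ uniformly in $n$, by \eqref{ul}. If $\eps$ is small, \eqref{phase} bounds the exponential by $e^{-\eps t_n|\im l|}$. Extend $\beta$ to a smooth function on $\C$ supported close to the interval. By Stokes' theorem,
\[
\Big|\int\beta\,[\psi^\pm(l)]_n\,dl\Big|\le C\int_0^\eps e^{-\eps t_ns}s^{-1/2}\,ds\longrightarrow0 .
\]

\medskip
(ii) The limiting jump. For $k\in U$, let $B$ be the set of real $l\sim k$ that lie strictly between $k$ and $c/(12k)$. This set is finite. The sign in \eqref{phase} is negative for $l\in B$ and positive for every other $l\ne k$. Let $\chi$ and $\omega$ be given by Proposition \ref{prop:jump}. Then $\omega$ and the coefficients in \eqref{jump-} are continuous on $I_0$. By \eqref{kill},
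\[
[\chi]_n-F_n^-\rightharpoonup0 .
\]
Next, project $\chi-\omega\psi^+(k)$ orthogonally onto the span of the first $m$ branches in \eqref{jump+}. The bracket of this projection tends weakly to zero, by \eqref{kill}. The norm of the error is continuous in $k$ and decreases to zero as $m\to\infty$, uniformly by Dini's theorem. By \eqref{bracket}, the bracket of the error is then small in $L^2(I_0)$, uniformly in $n$. Thus $[\chi]_n-\omega F_n^+\rightharpoonup0$.

We conclude that $F^-=\omega F^+$ almost everywhere on $\R$. Applying \eqref{bracket} to $\omega^{-1/2}\chi$, we also obtain
\begin{equation}\label{cellbd}
\int_I\omega|F^+|^2\,dk\le C\|f\|^2\quad\text{for every cell }I .
\end{equation}

\medskip
(iii) Removal of the jump. By Proposition \ref{prop:jump}, there is an outer function $\delta$ in $\C^+$ with $|\delta|^2=\omega$ on $\R$. Put $\delta=1/\delta^*$ in $\C^-$. The two boundary values of $\delta F$ then agree.

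Suppose that $f$ is supported in $x_0\le x\le x_0+\ell$. The functions
\[
(k+i)^{-r-2}e^{-ikx_0}q\delta F\quad\text{and}\quad(k-i)^{-r-2}e^{-ik(x_0+\ell)}q\delta F
\]
belong to the Smirnov classes of $\C^+$ and $\C^-$, respectively. By \eqref{cellbd}, they lie in the Hardy spaces, with norms at most $C\|f\|$. By Morera's theorem $q\delta F$ is entire, and
\[
|e^{-ikx_0}q\delta F|\le C\jk^{r+2}|\im k|^{-1/2}e^{\ell|\im k|}\|f\| .
\]
Since $f$ is arbitrary, $P$ is entire in $k$. Choosing $\ell=\jk^{-1}$ and summing over such intervals gives
\[
\|P(k)\|_{L^\infty_{t,y}L^2_{\rm ul}}\le C\jk^{r+3}|\im k|^{-1/2}.
\]
The mean value property removes the factor $|\im k|^{-1/2}$, and Liouville's theorem finishes the proof.
\end{proof}

\subsection{The Reconstruction Formula}\label{sub:recon}

Write $P=\sum p_jk^j$ and $\cP=\sum p_jD^j$. Let
\[
V=\ker\Xi(D)=\bigoplus_{k\in\Lambda}V_k,
\]
where $V_k$ consists of the elements of the form (polynomial)$\,\cdot\,e^{ikx}$.

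\begin{proposition}\label{prop:recon}
Up to a constant factor of modulus one, $P$ is monic of degree $r$. Its coefficients are smooth, and their derivatives are bounded by constants depending only on $u_0$. There is an $r$-dimensional subspace $W\subset V$, invariant under $\mathcal U=e^{-2\pi iD^2}$, such that
\[
\ker\cP(t,y)=e^{-iyD^2+4itD^3}W .
\]
Formula \eqref{cluster} holds, with $f_1,\dots,f_r$ the free evolutions of a basis of $W$.
\end{proposition}

\begin{proof}
(i) The limiting equations. Fix $k\notin\R\cup\Lambda$. By \eqref{ul} and the Sobolev inequality in $x$,
\[
\|u\mu\|_{L^2(\Sigma)}\le C_k\big(\|u\|_{L^2}+\|u_x\|_{L^2}\big).
\]
By Lemma \ref{lem:elliptic}(i), $\partial_x\mu_n$ and $|\partial_y|^{1/2}\mu_n$ are bounded in $L^\infty_tL^2(\Sigma)$. Together with \eqref{teq} and the Aubin-Lions lemma, this shows that $\mu_n\to\mu_\infty$ strongly in $L^2_{\rm loc}$. We can thus pass to the limit in the equations. We find that $Pe_k$ solves \eqref{Lax} with coefficients $v,\tilde w$, and that $P_x\in L^\infty_tL^2(\Sigma)$. From \eqref{wronsk},
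\begin{equation}\label{Pwronsk}
\frac1{2\pi}\int_\T\big(2ikPP^*+P_xP^*-PP_x^*\big)dy=2ik\,\Xi(k).
\end{equation}

Comparing leading terms shows that $P$ has degree $r$ and that $|p_r|^2$ has mean $1$ in $y$. The coefficients of $k^{r+1}$ and $k^r$ in $(\Delta_k+v)P=0$ give
\[
\partial_xp_r=0,\qquad i\partial_yp_r+2i\partial_xp_{r-1}+vp_r=0 .
\]
Average the second equation over long $x$-intervals, with a smooth weight. Derivatives in $x$ and terms with a factor in $L^2(\Sigma)$ have average zero, so $\partial_yp_r=0$. The same argument applied to \eqref{teq} gives $\partial_tp_r=0$. We may therefore take $p_r=1$, and then
\begin{equation}\label{vrec}
v=-2i\partial_xp_{r-1}.
\end{equation}
Let $L_0,M_0$ be the operators \eqref{Lax} with zero potential, and let $L_v,M_v$ be those with coefficients $v,\tilde w$. The equations for $Pe_k$ say that
\begin{equation}\label{intertwine}
L_v\cP=\cP L_0,\qquad M_v\cP=\cP M_0 .
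\end{equation}

\medskip
(ii) The identity $\cP^*\cP=\Xi(D)$. Fix $t$ outside a null set, and let $f,g\in C_c^\infty(\R^2)$. The functions $\cP f$, $v\cP f$, and $L_0\cP f$ lie in $L^2(\R^2)$, and likewise for $g$. Since $L_0$ is self-adjoint and $v$ is real,
\[
(\cP L_0f,\cP g)_{L^2}=(L_v\cP f,\cP g)_{L^2}=(\cP f,\cP L_0g)_{L^2}.
\]
Thus the operator $\cP^*\cP=\sum a_jD^j$, whose coefficients are distributions, commutes with $L_0$:
\[
i\partial_ya_j+\partial_x^2a_j+2i\partial_xa_{j-1}=0 .
\]
The symbol $\sum a_jk^j$ differs from $PP^*$ by $x$-derivatives of uniformly locally integrable functions. If $a_{j+1}$ is constant, then $\partial_xa_j=0$, and averaging in $x$ gives $\partial_ya_j=0$. By downward induction every $a_j$ is constant. The symbol therefore equals the mean of $PP^*$, which is $\Xi$ by \eqref{Pwronsk}.

For almost every $(t,y)$, we now have $(\cP f,\cP g)_{L^2(\R)}=(f,\Xi(D)g)_{L^2(\R)}$ for $g\in C_c^\infty(\R)$ and, by approximation, for $f\in H^r_{\rm loc}(\R)$. Hence $\ker\cP(t,y)\subset V$.

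\medskip
(iii) Regularity. Consider the monic operators of order $r$ whose kernel lies in $V$ and whose coefficients obey our bound in $L^2_{\rm ul}$. Solutions of a linear ODE depend continuously on its coefficients in the weak topology of $L^2_{\rm loc}$, so this set is weakly compact. On it, the coefficients are quotients of determinants formed from a basis of the kernel, and the denominator is a nowhere vanishing Wronskian. So the weak topology agrees there with that of $C^\infty_{\rm loc}$. The set is also invariant under translations. Therefore all $x$-derivatives of the $p_j$ are uniformly bounded.

By \eqref{vrec} and the coefficient of $k^r$ in \eqref{teq}, $v$ and $\tilde w$ are polynomials in the $p_j$ and their $x$-derivatives. The two equations for $P$ then bound all derivatives in $y$ and $t$.

By \eqref{intertwine}, $L_0$ and $M_0$ map smooth sections of $\ker\cP(t,y)$ to sections. The kernel is thus carried by the free flows on $V$. Since $\cP$ is periodic in $y$, we have $\mathcal UW=W$. Finally, Abel's formula gives $\partial_x\log\Wr=-ip_{r-1}$, and \eqref{vrec} becomes \eqref{cluster}.
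\end{proof}

\subsection{Selection of the Velocity}\label{sub:vel}

The next argument is a simple case of the principle, due to Bena\"im and Hirsch \cite{BH}, that limit points of an asymptotic pseudotrajectory are chain recurrent.

\begin{lemma}\label{lem:split}
The space $W$ is the direct sum of its intersections with the spaces $\bigoplus_{k\in\mathfrak b}V_k$, where $\mathfrak b$ runs over the blocks for the velocity $c$.
\end{lemma}

\begin{proof}
Pass to a subsequence with $t_{n+1}\ge2t_n$. The piecewise linear function with $x(t_n)=x_n$ then satisfies $x'(t)\to c$. Fix distinct points $k_0,\dots,k_r\notin\R\cup\Lambda$. Let $z(t)$ be the translate of $(\mu(k_0),\dots,\mu(k_r))$ by $(t,x(t))$. By \eqref{ul}, the curve $z$ lies in a compact metrizable subset $\mathcal X$ of $L^2_{\rm loc}(\R^3;\C^{r+1})$ with the weak topology. Let $\Omega$ be its set of limit points as $t\to\infty$.

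Propositions \ref{prop:poly} and \ref{prop:recon} apply to every point of $\Omega$, with the same function $\delta$. By polynomial interpolation and the uniform bounds on derivatives, the space $W$ is a continuous function on $\Omega$. If $z(\tau_n)\to z_\infty$ and $s_n\to s$, then $z(\tau_n+s_n)$ tends to the translate of $z_\infty$ by $(s,cs)$. This translation replaces $W$ by $e^{sA}W$, where $A=i(cD+4D^3)$.

Decompose $\bigwedge^rV=\bigoplus E_\alpha$ according to the real parts $\alpha$ of the eigenvalues of the induced generator. Choose a Hermitian norm in which the generalized eigenspaces are orthogonal and the nilpotent part of the generator is small. Fix $\alpha_0$. Let $g(W)\in[0,1]$ be the squared norm of the component in $\bigoplus_{\alpha>\alpha_0}E_\alpha$ of a unit vector spanning $\bigwedge^rW$. Then $g(e^{sA}W)$ is nondecreasing in $s$, and for some $\varrho>1$,
\[
g(e^AW)\ge\varphi(g(W)),\qquad\varphi(g)=\frac{\varrho g}{1-g+\varrho g}.
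\]
Extend $g$ continuously from $\Omega$ to a map $\mathcal X\to[0,1]$, and put $b(t)=g(z(t))$. By compactness, as $t\to\infty$,
\[
b(t+1)\ge\varphi(b(t))-o(1),\qquad\inf_{0\le s\le1}b(t+s)\ge b(t)-o(1).
\]
Since $\varphi(g)>g$ on $(0,1)$, these inequalities force $b(t)\to1$ whenever $\limsup b(t)>0$. So $g$ takes only the values $0$ and $1$ on $\Omega$.

This holds for every $\alpha_0$, and hence $\bigwedge^rW$ lies in a single $E_\alpha$. It follows that $W$ is invariant under the operator that multiplies $V_k$ by $\im(ck+4k^3)$. The joint generalized eigenspaces of this operator and $\mathcal U$ are the spaces in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Only the decay and the lower bound remain. Since $0\notin\Lambda$, the operator $\mathcal U$ acts on each $V_k$ as a single Jordan block. Its invariant subspaces there are the spaces $\ker(D-k)^m$.

The space $W$ splits according to the classes of $\sim$, and within a class the numbers $\im k$ are distinct. By Gaussian elimination, $W$ has a basis whose leading terms as $x\to+\infty$ are linearly independent, each leading term lying in a single $V_k$. The other terms are exponentially smaller. The leading terms in $V_k$ span a $\mathcal U$-invariant space $\ker(D-k)^{m_k}$. Therefore
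\[
P(k)\longrightarrow P_+(k)=\prod_{k'\in\Lambda}(k-k')^{m_{k'}}\qquad\text{as }x\to+\infty,
\]
exponentially and with all derivatives. The same argument applies at $-\infty$. By \eqref{vrec}, $v$ decays exponentially, so it is a cluster.

Set $t=0$. Since $v(0)\ne0$, the polynomial $P$ is not divisible by $P_+$. Hence there are $k'\in\Lambda$ and $j<m_{k'}$ such that $P=(k-k')^j\tilde P$ and $\nu=\tilde P(k')\not\equiv0$. The function $\nu$ is bounded, solves $(\Delta_{k'}+v)\nu=0$, and vanishes at $x=+\infty$. Lemma \ref{lem:elliptic}(ii) gives $\|v(0)\|_{L^3}\ge\min_{k\in\Lambda}c_k$.
\end{proof}

We close this section by identifying the simplest clusters.

\begin{lemma}\label{lem:two}
If every block is a single point, there is no cluster. Suppose instead that the only blocks with more than one point are $\{k,l\}$ and $\{\bar k,\bar l\}$, where $k$ is a simple root of $\Xi$ with $\im k>0$. If $l=\bar k$, every cluster is a translate of $Q_{\im k}$. If $l\ne\bar k$ and a cluster exists, then $\im l>0$ and the cluster is a translate of $Q_{k,l}$.
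\end{lemma}

\begin{proof}
The space $\bigoplus_{k'}(W\cap V_{k'})$ is $\mathcal U$-invariant, so it equals $\ker\pi(D)$ for a polynomial $\pi$. Replacing $W$ by $\pi(D)W$ multiplies the Wronskian by an exponential and leaves $v$ unchanged. After this replacement, one-point blocks contribute nothing. The block $\{k,l\}$ contributes at most one function, which is an eigenvector of $\mathcal U$ and has the form $e_k+\beta e_l$ with $\beta\ne0$. The same holds for the conjugate block.

Write $\theta(k)-\theta(l)=\varphi+i\xi$. Up to an exponential factor, the Wronskian of one or of two such functions is, respectively,
\[
\tau=1+B_0e^{-\xi\pm i\varphi}\qquad\text{or}\qquad\tau=1+(B_1e^{i\varphi}+B_2e^{-i\varphi})e^{-\xi}+B_3e^{-2\xi}.
\]
All the $B_j$ are nonzero, and a direct computation gives
\[
\frac{B_1B_2}{B_3}=\frac{(\bar k-k)(\bar l-l)}{(\bar l-k)(\bar k-l)}=\frac{4\im k\im l}{|k-\bar l|^2}.
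\]
Since $v=2\partial_x^2\log\tau$ is real and smooth, and $\tau\to1$ as $\xi\to\infty$, we have $\tau>0$. The phase $\varphi$ is constant in $(x,y)$ exactly when $l=\bar k$. In that case the first formula applies and gives a line soliton. Otherwise the first formula is impossible, and the second requires $B_2=\overline{B_1}$ and $B_3>0$. This is a translate of \eqref{chain}.
\end{proof}

\section{Asymptotics of the Solution}\label{sec:asy}

\subsection{Soliton Resolution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We extract profiles in the usual way. Summing the Sobolev inequality over unit intervals $I$ gives
\[
\|f\|_{L^3}^3\le C\|f\|_{\mathbf H}^2\sup_I\|f\|_{L^3(I\times\T)} .
\]
Suppose that $J\ge0$ profiles have been found, and let $f_n$ be the remainder in \eqref{resolution}. It is bounded in $\mathbf H$. If $f_n$ does not tend to zero in $L^3$, then along a subsequence some translates $f_n(\cdot+x_n,\cdot)$ have a nonzero weak limit. The translates by $x_{j,n}$ tend weakly to zero, so $|x_n-x_{j,n}|\to\infty$. The new limit is thus also the weak limit of $u(t_n,\cdot+x_n,\cdot)$.

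By \eqref{tight}, $x_n/t_n$ is bounded, and we may assume that it converges. Theorem \ref{thm:limit} shows that the new profile is a cluster. Since the profiles separate, $Jc_0^3\le\sup_t\|u(t)\|_{L^3}^3$, and the process stops after a bounded number of steps. Interpolation with the bounds in $L^2$ and $L^6$ gives \eqref{resolution} for $2<p<6$.

If $\Lambda$ is empty there are no clusters, so $u(t)\to0$ in $L^p$. Otherwise, let $k$ be a root of $q$. The function $\nu=(q\mu)(k)$ solves $\nu+G_k(u\nu)=0$. It is nonzero at $t=0$, and hence for all $t$ by \eqref{gronwall}. Lemma \ref{lem:elliptic}(ii) gives $\|u(t)\|_{L^3}\ge c_k$ for all $t$. By interpolation, $u(t)$ does not tend to zero in $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
By Lemma \ref{lem:two}, all clusters of a given velocity $c$ are translates of one traveling wave $Q$. Let $\sigma$ be smaller than the gaps between the possible velocities. By Theorem \ref{thm:main}, every limit point of the bounded continuous function
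\[
t\longmapsto\int_{|x-ct|<\sigma t}|u|^3\,dx\,dy
\]
is an integer multiple of $\|Q\|_{L^3}^3$. This function therefore converges, and the number of copies of $Q$ in \eqref{resolution} does not depend on the sequence. This fixes the list $Q^1,\dots,Q^J$.

For each $m$, consider the sums of translates of these waves with $|x_i-x_j|\ge m$ and $|x_j/t-c_j|\le1/m$. By Theorem \ref{thm:main}, the $L^p$ distance from $u(t)$ to this set tends to zero. It remains to let $m$ increase slowly with $t$.
\end{proof}

\subsection{Perturbations of the Line Soliton}

We now assume \eqref{ball}, and we write $Q_\kappa$ for $Q_\kappa(0)$. The perturbation may create small solitons, and we must show that none of them travels with the large one.

\begin{lemma}\label{lem:poles}
Let $\eta>0$ be small, and let $\eps_0$ be small depending on $\eta$. Then $\Lambda=\{k_+,\bar k_+\}\cup\Lambda'$, where $k_+=i\kappa+O(\eps)$ is a simple root of $\Xi$ that depends real analytically on $u_0$, and
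\begin{equation}\label{nearreal}
\dist\big(k^2,\ \N_0\cup(\N-\kappa^2)\big)<\eta\qquad\text{for }k\in\Lambda' .
\end{equation}
There are $C$ and $m_0$, independent of $\eta$ and $u_0$, with the following property. If $k\in\Lambda'$ and $k^2=m+\zeta^2$, where $m\ge m_0$ is an integer and $|\zeta|^2<\eta$, then
\begin{equation}\label{threshold}
|\re\zeta|\le Cm^{-5/2}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Location of the poles. The operator $(1+G_kQ_\kappa)^{-1}G_k$ is diagonal in $n$. If $\sigma_l=\sigma_{-l}$ in mode $n$, then $n\le0$, and \eqref{gbd} gives $|g_n|\le4/|k|$. The equation in this mode is of Volterra type, so its resolvent kernel is uniformly bounded away from $k=0$.

In the other modes, either $n\ge1$, or $n=0$ and $\im k<0$. Let $l$ be the root of $l^2=k^2-n$ with $\im l\ge|\im k|$. The resolvent kernel is
\[
e^{-ik(x-x')+il|x-x'|}\,\frac{(l+i\kappa\tanh\kappa x_>)(l-i\kappa\tanh\kappa x_<)}{2il\,(l^2+\kappa^2)},
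\]
where $x_>$ and $x_<$ are the larger and the smaller of $x,x'$. It is uniformly bounded unless $l$ is near $0$ or $i\kappa$. A Neumann series in $u_0-Q_\kappa$ now shows that $1+G_ku_0$ is invertible unless $|k+i\kappa|<\eta$ or the inequality in \eqref{nearreal} holds.

At $k=-i\kappa$, the inverse of $1+G_kQ_\kappa$ has a simple pole with a residue of rank one. Such a pole persists under small perturbations, remains the only one nearby, and depends analytically on the perturbation \cite{GS}. Call the perturbed pole $\bar k_+$. For $u_0=Q_\kappa$ we have $\mu=(k+i\kappa\tanh\kappa x)/(k+i\kappa)$. By continuity of the residue, $\bar k_+$ is a pole of $\mu$.

\medskip
(ii) Proof of \eqref{threshold}. Either $k$ or $\bar k$ is a pole. By the reflections in the proof of Proposition \ref{prop:zero}, we may assume that this pole and $\zeta$ lie in the first quadrant. With $\lambda=\zeta^2$, there is then $0\ne\phi\in Y$ such that
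\[
\phi+\Gamma f=\cE\cF\phi,\qquad f=u_0\phi .
\]
Take the $L^2$ inner product with $f$. The number $(\phi,f)$ is real, and $|\im(\Gamma f,f)|=\im\lambda\,\|\Gamma f\|_{L^2}^2$. The zero mode of $\Gamma f$ is $-\phi_0$. Hence
\begin{equation}\label{absorb}
\im\lambda\,\|\phi_0\|_{L^2(\R)}^2\le C|(\cE\cF\phi,f)|\le Cm^{-5/2}\|\phi\|_Y^2 .
\end{equation}
Here one factor $m^{-1/2}$ comes from $1/l_n$, and $m^{-2}$ comes from the bound on $f$ in $H^1(\T)$.

For some constant $b$, the equation in the zero mode can be written as
\[
\phi_0(x)=be^{i\zeta x}+\int_x^\infty\frac{\sin\zeta(x-x')}{\zeta}f_0(x')\,dx' .
\]
Regard this, together with the equations in the other modes, as a system for $\phi$ with $b$ given. For $u_0=Q_\kappa$ the system is uniformly invertible on $Y$. Indeed, the zero mode is of Volterra type, and the kernels from (i) are bounded in the other modes because $\kappa<1$. It remains invertible under \eqref{ball}, so $\|\phi\|_Y\le C|b|$.

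It follows that $|\phi_0-be^{i\zeta x}|\le C|b|e^{-\gamma x/2}$ for $x>0$. For small $\eta$ this gives $\|\phi_0\|_{L^2}^2\ge|b|^2/(4\im\zeta)$. Since $\im\lambda=2\re\zeta\im\zeta$, estimate \eqref{absorb} implies \eqref{threshold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
(i) The blocks. Let $k\sim l$ be distinct points of $\Lambda'$. By \eqref{nearreal}, we may write $k^2=a+\lambda$ and $l^2=b+\lambda$, with $|\lambda|<\eta$, and with $a\le b$ both in $\N_0$ or both in $\N-\kappa^2$. By \eqref{vel},
\[
c(k,l)=12\re k\re l+O(\eta).
\]
There are three cases.
\begin{itemize}
\item If $a=b$, then $l=-k$, so $c(k,l)\le C\eta$.
\item If $a=0<b$, then $|\re k|\le\sqrt\eta$, and $|\re k|\le Cb^{-5/2}$ for $b\ge m_0$. So $c(k,l)$ is small for small $\eta$, uniformly in $b$.
\item If $0<a<b$, then $c(k,l)=\pm12\sqrt{ab}\,(1+O(\eta))$.
\end{itemize}
The numbers $12\sqrt{ab}$ in the last case form a discrete set. They exceed $4$ unless $a=1-\kappa^2$, and by \eqref{nonexc} none equals $4\kappa^2$. Hence there is $\sigma>0$ such that, for small $\eta$, no pair in $\Lambda'$ has a velocity within $2\sigma$ of $4\kappa^2$.

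Let $|c-4\kappa^2|\le2\sigma$. A block for $c$ then contains at most one point of $\Lambda'$. If $\re k_+=0$, any $l\sim k_+$ in $\Lambda$ is imaginary, so $l\notin\Lambda'$ by \eqref{nearreal}. If $\re k_+\ne0$, then $\bar k_+\not\sim k_+$. By Lemma \ref{lem:two}, a cluster of velocity $c$ is therefore a translate of $Q_{\im k_+}$ in the first case. In the second case it is a translate of one of finitely many chains $Q_{k_+,l}$, with $l\in\Lambda'$ and $l^2-k_+^2\in\N$.

For all these waves $\rho$ is small. Thus the logarithm in \eqref{chain} equals $\kappa'|x|+O(1)$ at $t=0$, with $\kappa'$ close to $\kappa$. Testing against $(x_0-|x|)_+$ for a fixed large $x_0$ bounds their $L^2$ norms below by a constant depending only on $\kappa$.

\medskip
(ii) Convergence. By the orbital stability theorem of \cite[Theorem 1.4]{RT} (see also \cite{Ro}), for $\kappa<1$ there is a continuous function $\tilde x(t)$ such that
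\[
\sup_t\|u(t,\cdot+\tilde x(t),\cdot)-Q_\kappa\|_{\mathbf E}\longrightarrow0\quad\text{as }\|u_0-Q_\kappa\|_{\mathbf E}\to0 .
\]
By \eqref{constraints}, $\|u_0-Q_\kappa\|_{\mathbf E}\le C\eps$. Continuity of the flow at $Q_\kappa$ gives, for small $\eps_0$,
\[
|\tilde x(t+s)-\tilde x(t)-4\kappa^2s|\le\sigma/2,\qquad 0\le s\le1.
\]
By Theorem \ref{thm:limit}, every limit point of $u(t,\cdot+\tilde x(t),\cdot)$ is therefore a bounded translate of one of the waves in (i). The set of these limit points is connected in $L^2_{\rm loc}$, and different chains have different minimal periods in $y$. So only one wave $Q$ occurs.

Orbital stability and the lower bound in (i) exclude a second profile with $|c-4\kappa^2|\le2\sigma$. Theorem \ref{thm:main} now gives the stated convergence.

\medskip
(iii) The two cases. If $u_0$ is even in $y$, then $\mu(-\bar k;0,x,y)=\overline{\mu(k;0,x,-y)}$. Since $k_+$ is the only point of $\Lambda$ near $i\kappa$, it is imaginary.

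The condition $\re k_+\ne0$ is open. To see that it is dense, take $k$ close to $i\kappa$ with $\re k\ne0$, and let $l^2=k^2+1$, $\im l>0$. As $k\to i\kappa$, both $\im l$ and $\rho$ tend to zero. So $u_1=Q_{k,l}(0)$ belongs to $\mathcal D_\gamma$ and to the ball \eqref{ball}. The corresponding solution does not converge to a line soliton, so $\re k_+\ne0$ at $u_1$. By analyticity, $\re k_+$ has only finitely many zeros on the segment joining $u_1$ to any other point of the ball.
\end{proof}

\appendix

\section{Persistence of Regularity and Decay}\label{app}

We use Robert's theorem \cite[Theorem 1.1]{Ro}, after rescaling. It states that \eqref{KP} has a continuous global flow on $\mathbf E$, which conserves $\int u^2$ and $\int(u_x^2+3w^2-2u^3)$. If $\partial_x^ju_0\in\mathbf E$ for all $j$, the solution is the unique one with $\partial_x^ju\in C(\R;\mathbf E)$ for all $j$. Since $\|u\|_{L^3}^3\le\|u\|_{L^2}^{3/2}\|u\|_{L^6}^{3/2}$, every solution is bounded in $\mathbf E$.

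\begin{lemma}\label{lem:pde}
Let $u_0\in\mathcal D_\gamma$. Then $u,w,u_t\in C(\R;H^s(\Sigma))$ and $\partial^\alpha_{x,y}u\in C(\R;L^1H^s)$ for all $s$ and $\alpha$. Moreover, for $A\ge1$,
\begin{equation}\label{tight}
\int_{|x|>2A}u(t)^2\le\int_{|x|>A}u_0^2+\frac{C|t|}A .
\end{equation}
\end{lemma}

\begin{proof}
The energy method (see \cite{IN}) gives a local solution in $H^\infty=\bigcap_s H^s(\Sigma)$. Duhamel's formula for $w$ has the source $-3(u^2)_y$, so $w\in H^\infty$ as well. Thus this solution agrees with Robert's.

To continue it, we bound $\partial_x^j\partial_y^mu$ in $L^2$ on bounded time intervals, by induction on $m$. Robert's theorem covers $m\le1$. For $m\ge2$, the energy estimate contains the usual term controlled by $\|u_x\|_{L^\infty}$. It also contains the $L^2$ norms of the products
\[
\partial_x^a\partial_y^bu\cdot\partial_x^{a'}\partial_y^{b'}u,\qquad a+a'=j+1,\quad b+b'=m,
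\]
in which both factors are differentiated. If $b=0$, the first factor is bounded and $a'\le j$; the case $b'=0$ is symmetric. If $0<b<m$, we may assume $a'\le j$, and we place the factors in $L^2_yL^\infty_x$ and $L^\infty_yL^2_x$. In each case the norm of the product is at most $C(1+\sum_{i\le j}\|\partial_x^i\partial_y^mu\|_{L^2})$. Gronwall's inequality closes the induction.

By \eqref{constraints}, $\partial_x^{-1}u_t\in H^\infty$ at $t=0$. Duhamel's formula for $u_t$ has the source $-6(uu_t)_x$, so this persists. Hence $z=\partial_x^{-1}w_y\in C(\R;H^\infty)$. For a smooth weight $\phi(x)$, bounded with its derivatives,
\[
\frac d{dt}\int\phi u^2=\int\phi'\,(3w^2-3u_x^2+4u^3)+\int\phi'''u^2 .
\]
Taking $\phi$ to be a cutoff at scale $A$ gives \eqref{tight}.

Now take $\phi=\omega^2$ with $\omega=\langle x\rangle/\langle\eps x\rangle$, so that $|\phi'|\le C\omega$. Let $U=\partial_y^{-1}w$, and let $\bar u$ be the mean of $u$ in $y$. Then $U_x=u-\bar u$, and
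\[
\int\omega w^2=-\int\omega Uz_x=\int\big(\omega(u-\bar u)+\omega'U\big)z\le C(1+\|\omega u\|_{L^2}).
\]
The integrals of $\omega u_x^2$ and $\omega|u|^3$ obey the same bound. By Gronwall's inequality and the limit $\eps\to0$, $\langle x\rangle u$ is bounded in $L^2$ on bounded time intervals. Interpolation gives $\langle x\rangle^{3/4}\partial^\alpha_{x,y}u\in C(\R;L^2)$ for all $\alpha$, which implies the claim in $L^1H^s$.
\end{proof}

\end{document}
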